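\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hmargin=3cm,vmargin=3.2cm]{geometry}
\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{state}{Theorem}
\renewcommand{\thestate}{\Alph{state}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{para}[thm]{}
\numberwithin{equation}{section}
\newcommand{\leg}[2]{\Big(\frac{#1}{#2}\Big)}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\OO}{\mathscr O}
\newcommand{\ai}{\mathfrak a}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sD}{\mathscr D}

\title[The fourth moment of $r$-th order Hecke $L$-functions]
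{On the fourth moment of Hecke $L$-functions\\ of $r$-th order characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $r\ge3$, and let $F$ be a number field containing the $2r$-th roots of unity. We prove that the fourth moment of the central values of the Hecke $L$-functions attached to the $r$-th order residue symbols of square-free ideals of norm about $X$ has order of magnitude $X(\log X)^4$. We also prove the asymptotic formula predicted by random matrix theory, after averaging over a segment of the critical line of any length $T\le1$ with $T\log X\to\infty$. The same argument evaluates the averaged second moment of the $r$-th order twists of a tempered cusp form on $\mathrm{GL}_2$. All results are unconditional.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Summary of results}
We study the fourth moment of the Hecke $L$-functions attached to $r$-th order residue symbols. We find its order of magnitude at the central point. We also prove the conjectured asymptotic formula after an average along the critical line, over any range that is long compared with the mean spacing of the zeros. The first two moments of this family were evaluated by Diaconu, Ion, Pa\c sol and Popa \cite{DIPP}, and we work in their setting.

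\begin{para}
Fix $r\ge3$ and a number field $F\supset\mu_{2r}$. Fix a finite set $S$ of places which contains the archimedean and the ramified places, and for which the ring $\OO_S$ of $S$-integers is principal. Write $I(S)$ for the nonzero integral ideals prime to $S$, $|\ai|$ for the norm, and $q_v$ for the norm of a finite place. For $\ai\in I(S)$, let $\chi_\ai$ be the $r$-th order Hecke character of \cite{FHL}, \cite[\S3.1]{DIPP}. A superscript $S$ indicates that the Euler factors at $S$ are removed, and $\varrho$ is the residue of $\zeta_F^S$ at $1$.

Let $W\ne0$ be smooth and compactly supported in $(1,2)$, with $0\le W\le1$ and Mellin transform $\wt W$. Put
\[
\cM(X,t)=\sum_{\ai\in I(S)}\mu^2(\ai)\,\big|L^S(\tfrac12+it,\chi_\ai)\big|^4\,W\Big(\frac{|\ai|}X\Big),
\]
\[
\mathfrak c(t)=\frac{\varrho^5\,\wt W(1)}{12\,\zeta_F^S(2)}\prod_{v\notin S}\Big(1-\frac1{q_v}\Big)^4
\bigg(\frac1{q_v+1}+\frac{q_v}{r(q_v+1)}\sum_{\zeta^r=1}\big|1-\zeta q_v^{-1/2-it}\big|^{-4}\bigg).
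\]
The family is of unitary type, so one expects $\cM(X,t)\sim\mathfrak c(t)X(\log X)^4$. The factor $1/12$ is the one predicted by Keating and Snaith \cite{KS}.

Let $\phi$ be a function that is real on $\mathbf R$, and holomorphic and rapidly decreasing in the strip $|\Im u|\le1$. An example is $\phi(u)=e^{-u^2}$.
\end{para}

\begin{state}\label{thmA}
For large $X$, uniformly for $1/\log X\le T\le1$,
\[
\frac1{X(\log X)^4}\int_{\mathbf R}\cM(X,Tu)\phi(u)\,du=\int_{\mathbf R}\mathfrak c(Tu)\phi(u)\,du
+O\bigg(\frac1{T\log X}+\frac{(\log\log X)^3}{\sqrt{\log X}}\bigg).
\]
\end{state}

Without any average in $t$, we obtain the correct order of magnitude, and an upper bound within a factor $2$ of the prediction.

\begin{state}\label{thmB}
As $X\to\infty$,
\[
X(\log X)^4\ll\sum_{\ai\in I(S)}\mu^2(\ai)\big|L^S(\tfrac12,\chi_\ai)\big|^4W\Big(\frac{|\ai|}X\Big)
\le\big(2\mathfrak c(0)+o(1)\big)X(\log X)^4 .
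\]
\end{state}

\begin{para}
The proofs regard $L(s,\chi)^2$ as a twist of the Eisenstein representation $1\boxplus1$, and they apply equally to cusp forms. For a representation $\pi$ of $\mathrm{GL}_2(\mathbf A_F)$ unramified outside $S$, put
\[
\cM_\pi(X,t)=\sum_{\ai\in I(S)}\mu^2(\ai)\big|L^S(\tfrac12+it,\pi\otimes\chi_\ai)\big|^2W\Big(\frac{|\ai|}X\Big).
\]
\end{para}

\begin{state}\label{thmC}
Let $\pi$ be unitary, cuspidal and tempered. Then Theorem~\ref{thmA} and the upper bound in Theorem~\ref{thmB} hold with $\cM_\pi$ in place of $\cM$, with $X\log X$ in place of $X(\log X)^4$, and with the positive function $\mathfrak c_\pi$ of \eqref{eq:const} in place of $\mathfrak c$.
\end{state}

For example, Theorem~\ref{thmC} applies to the twists over $\mathbf Q(\mu_{2r})$ of any elliptic curve over $\mathbf Q$ without complex multiplication.

\begin{rem}
We do not prove the asymptotic formula for $\cM(X,0)$ itself. Formula \eqref{eq:split} reduces it to cancellation in one sum that contains the root numbers. The average over $t$ is used only to bound that sum.
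\end{rem}

\subsection{Prior and related developments}
For $r\ge3$, the first and second moments with correction factors were computed by Friedberg, Hoffstein and Lieman \cite{FHL} and by Diaconu \cite{Di04}. The second moment over square-free ideals was obtained in \cite{DFDS} for $r=3$, in \cite{CFD} for $r=4$, and in \cite{DIPP} for all $r$. De Faveri \cite{dF} then improved the error terms. For the first moment of cubic twists on $\mathrm{GL}_2$, see \cite{BFH}. We know of no asymptotic formula, with or without an average in $t$, for a moment beyond the second in any of these families over a number field.

The large sieve of Blomer, Goldmakher and Louvel \cite{BGL} bounds the fourth moment by $X^{4/3+\varepsilon}$. Its improvement in \cite{dF} gives $X^{1+1/r+\varepsilon}$. The latter inequality is optimal for $r=3,4$ \cite{FDH}, and is expected to be optimal for all $r$, so one has to use the specific coefficients. For sextic characters over $\mathbf Q(\sqrt{-3})$, the bound $X^{1+\varepsilon}$ is contained in the recent preprint \cite{OAI}; see \cite{Liu} for sextic characters over other fields. From \cite{OAI} we take the idea of applying Poisson summation twice and amplifying the intermediate sum of Gauss sums by $r$-th powers. We use no result of those two papers.

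In the quadratic case, Heath-Brown's large sieve \cite{HB} gives the fourth moment up to a factor $X^\varepsilon$. Li \cite{Li} removed this factor for twists of modular forms, by an induction in which inflation by squares provides a contraction. Shen and Stucky \cite{SS} used his method to evaluate the fourth moment of quadratic Dirichlet $L$-functions. Our induction is modelled on Li's. The use of an average in $t$ to dispose of unbalanced terms goes back to Conrey, Iwaniec and Soundararajan \cite{CIS}.

\subsection{The overall strategy of the proof}
Let $\lambda$ be the divisor function, or the Hecke eigenvalues of $\pi$. Let $\cS(X,N)$ be the mean square, over $|a|\asymp X$, of a smooth sum of $\lambda(m)\chi_a(m)|m|^{-1/2}$ of length $N$. The critical length is $N=X$. Poisson summation gives, roughly,
\[
\cS(X,N)=\text{diagonal}+\frac XN\,\cT\Big(\frac{N^2}X,N\Big),
\]
where $\cT(H,N)$ is the mean square, over $|h|\le H$, of a sum of $\lambda(m)$ against Gauss sums $g(h,m)$.

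The dual sum is not an $L$-function when $r\ge3$. However, it is nearly invariant under $h\mapsto hb^r$, so $H^{-1/r}\cT(H,N)$ is essentially increasing in $H$. We raise $H$ from $N$ to $PN$ and gain a factor $P^{-1/r}$. A second Poisson summation leads to $\cS(N/P,N)$, where the functional equation shortens the sum over $m$. For a large constant $P$ this cycle is a contraction, provided that no step loses more than a constant. There are two obstacles to this.

First, common factors of the two variables in the square cause logarithmic losses. We avoid them by giving the non-square-free $a$ the weights they have in the perfect multiple Dirichlet series of \cite{Di04} and \cite[\S5.5]{DIPP}. With these weights both mean squares are positive, and they are exactly dual to each other for arbitrary cube-free coefficients (Lemma~\ref{lem:kernel}).

Second, for the divisor function the $r$-th powers $a$ contribute about $X^{1/r}N$ to $\cS$, which exceeds the main term. They must be kept when we apply Poisson summation. We annihilate their contribution with a differential operator. This operator can be inverted up to an error that is again a contraction, because $1/r<1/2$.

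The resulting bounds are stated in Theorem~\ref{thm:key} and proved in Sections~\ref{sec:res} and~\ref{sec:ind}. Section~\ref{sec:sieve} passes to square-free ideals, and Section~\ref{sec:end} completes the proofs.

\section{Notation and definitions}

\subsection{Ideals and characters}
\begin{para}
Put $F_S=\prod_{v\in S}F_v$ and $\mathscr G=F_S^\times/F_S^{\times r}$. The group $\mathscr U=\OO_S^\times/\OO_S^{\times r}$ is a free $\mathbf Z/r\mathbf Z$-module. It embeds in $\mathscr G$: an $S$-unit that is an $r$-th power in $F_S$ defines an unramified Kummer extension split at $S$, and $\OO_S$ is principal. Hence $\mathscr G=\mathscr U\times R$ for a subgroup $R$, which we fix.

For each prime in $I(S)$, choose a generator in $\OO_S$ whose image lies in $R$, and extend this choice multiplicatively. We identify ideals with these generators and call the resulting monoid $I$. Sums over $a,b,d,e,f,h,k,\ell,m,n$ are over $I$, and $p$ denotes a prime of $I$. We write $[m]\in R$ for the class of $m$, and $\tau$, $\omega$, $\rad$ have their usual meanings. The dual group $\widehat R$ is the group of Hecke characters of order dividing $r$ that are unramified outside $S$.
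\end{para}

\begin{para}\label{par:chars}
The $r$-th power residue symbol $(\frac am)$ is taken to be $0$ when $(a,m)\ne1$. For coprime nonzero $m,n\in\OO_S$ we have $(\frac mn)=\langle m,n\rangle(\frac nm)$, where $\langle\cdot,\cdot\rangle$ is a bicharacter of $\mathscr G$ given by Hilbert symbols. Since $-1\in F^{\times r}$, we have $\langle m,m\rangle=1$ and $(\frac{-1}m)=1$.

All Hecke characters below are primitive and of order dividing $r$, and $q(\chi)$ is the norm of the part of the conductor of $\chi$ outside $S$. From now on, $\chi_a$ is the character that equals $(\frac am)$ at every $m$ prime to $a$. It is ramified at $p$ exactly when $r\nmid v_p(a)$, and then tamely. Its components at $S$ depend only on $[a]$. The character $\chi_\ai$ of the introduction is $\psi\chi_a$, with $\psi\in\widehat R$ depending only on $[a]$.
\end{para}

\subsection{$L$-functions}
\begin{para}
Let $\pi$ be either $1\boxplus1$ or as in Theorem~\ref{thmC}, and put $\nu=4$ or $\nu=1$ accordingly. Set
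\[
\Lambda(x)=(\log(2+x))^{\nu-1},\qquad L^S(s,\pi)=\sum_m\frac{\lambda(m)}{|m|^s},\qquad
L^S(s,\pi\times\wt\pi)=\sum_m\frac{\lambda^*(m)}{|m|^s}.
\]
Then $|\lambda|\le\tau$ and $|\lambda|^2\le\lambda^*$. Let $R_\pi=\lim_{s\to1}(s-1)^\nu L^S(s,\pi\times\wt\pi)$. By Rankin--Selberg theory \cite{Ja}, for some $\delta>0$,
\begin{equation}\label{eq:RS}
\sum_{|m|\le x}\lambda^*(m)=xP_\pi(\log x)+O(x^{1-\delta}),
\end{equation}
where $P_\pi$ has degree $\nu-1$ and leading coefficient $R_\pi/(\nu-1)!$. We define
\begin{equation}\label{eq:const}
\mathfrak c_\pi(t)=\frac{2\varrho\wt W(1)R_\pi}{\nu!\,\zeta_F^S(2)}\prod_p\frac1{L_p(1,\pi\times\wt\pi)}
\bigg(\frac1{|p|+1}+\frac{|p|}{r(|p|+1)}\sum_{\zeta^r=1}\Big|\sum_{i\ge0}\frac{\lambda(p^i)\zeta^i}{|p|^{i(1/2+\sqrt{-1}\,t)}}\Big|^2\bigg).
\end{equation}
For $\pi=1\boxplus1$ we have $\cM_\pi=\cM$ and $\mathfrak c_\pi=\mathfrak c$.
\end{para}

\begin{para}
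The function $L^S(s,\pi\otimes\chi)$ is entire unless $\nu=4$ and $\chi=1$. By \cite{JL}, it satisfies
\begin{equation}\label{eq:FE}
L^S(s,\pi\otimes\chi)=\epsilon(\chi)\,q(\chi)^{1-2s}\,\gamma_\chi(s)\,\ov{L^S(1-\bar s,\pi\otimes\chi)},\qquad|\epsilon(\chi)|=1 .
\end{equation}
Here $\gamma_\chi$ is the product of the local $\gamma$-factors at $S$, so it takes only finitely many forms. It has modulus $1$ on the critical line. It is holomorphic, with polynomial growth on vertical lines, for $\Re s<1$, and the same holds for $1/\gamma_\chi$ when $\Re s>0$.
\end{para}

\subsection{Sequences and test functions}
\begin{para}
A sequence is \emph{admissible} if, up to a scalar of modulus at most $1$, it has the form
\[
c(m)=\psi(m)\prod_pc_p(v_p(m))
\]
with the following properties.
\begin{itemize}
\item $\psi$ is a Hecke character. We put $q=q(\psi)$.
\item $c_p(i)=0$ for $i\ge3$, and $|c_p(i)|\le3$ for all $i$.
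\item $c_p(i)=\lambda(p^i)$ for $i\le2$, for all $p$ outside a finite set $\cP$ that contains the primes of $I$ at which $\psi$ ramifies.
\end{itemize}
Admissibility is preserved by twisting with $\widehat R$, by passing to $\partial_ec(m)=c(em)$, and by multiplying by $1_{(m,e)=1}$ or by $(\frac em)$. The last three operations add the primes of $e$ to $\cP$. Only the last one changes $q$, and it multiplies $q$ by at most $|\rad e|$. The restriction of $c$ to a class in $R$ is a linear combination of its twists by $\widehat R$. By \eqref{eq:RS},
\begin{equation}\label{eq:l2}
\sum_{|m|\le x}|c(m)|^2\ll27^{|\cP|}x\Lambda(x).
\end{equation}
\end{para}

\begin{para}\label{par:test}
Fix a smooth $U\ge0$ supported in $[\frac12,2]$ with $\sum_{j\in\mathbf Z}U(x/2^j)=1$, and put $U_t(x)=U(x)x^{it}$. A \emph{test function of frequency $t$} is a function $V(x)=V_1(x)x^{it}$, with $V_1$ in a fixed bounded subset of $C_c^\infty(0,\infty)$. By Mellin inversion,
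\begin{equation}\label{eq:frame}
V(x)=\sum_{|j|\ll1}\frac1{2\pi}\int_{\mathbf R}\wt{V_1}(iu)\,2^{ij(t-u)}\,U_{t-u}(x/2^j)\,du .
\end{equation}
We put
\[
V^\flat=\Big(x\frac d{dx}+\frac1r\Big)^2V,\qquad\kappa=\frac1{10r},\qquad\cC=(1+|t|)\,2^{|\cP|}.
\]
The letter $D$ denotes an exponent that depends only on $F,S,r,\pi$ and may change from line to line. It never depends on the exponents $B,B'$ introduced below. Implied constants, including those in factors $O(1)^{\omega(e)}$, may depend on $B$ and $B'$.
\end{para}

\section{Gauss sums and the perfect kernel}

\subsection{The kernel}
\begin{para}
Let $\mathbf e$ be the standard additive character of $F_S$. Then $\OO_S$ is its own annihilator. For a function $f$ on $\OO_S/(k)$, put $\hat f(h)=\sum_{x\bmod k}f(x)\mathbf e(hx/k)$. Let
\[
g(h,m)=\sum_{x\bmod m}\leg xm\mathbf e(hx/m).
\]
We have $g(h,km)=(\frac km)(\frac mk)g(h,k)g(h,m)$ when $(k,m)=1$. For $i=1,2$, the sum $g(h,p^i)$ vanishes unless $v_p(h)=i-1$, and in that case it has modulus $|p|^{i-1/2}$. This uses $r\ge3$. It follows that, for cube-free $m$,
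\begin{equation}\label{eq:gauss}
|g(h,m)|\le|m|\,|\rad m|^{-1/2},\qquad g(hb^r,m)=1_{(m,b)=1}\,g(h,m).
\end{equation}
\end{para}

\begin{para}
Write $e\prec a$ if $e\rad(e)\mid a$. For cube-free $m,n$ and $a\in\OO_S$, define
\[
K(m,n;a)=\sum_{\substack{e\mid(m,n)\\e\prec a}}|e|\leg a{m/e}\ov{\leg a{n/e}},\qquad
C(m,n;a)=\ov{\langle m,n\rangle}\!\!\sum_{\substack{x\bmod m,\ y\bmod n\\xn-ym\equiv a\bmod mn}}\!\!\leg xm\ov{\leg yn}.
\]
Both are periodic in $a$ modulo $mn$. Both are multiplied by $(\frac um)\ov{(\frac un)}$ when $a$ is multiplied by an element $u$ prime to $mn$. The Fourier transform of $C(m,n;\cdot)$ is $\ov{\langle m,n\rangle}\,g(h,m)\ov{g(h,n)}$. For square-free $a$ we simply have $K(m,n;a)=(\frac am)\ov{(\frac an)}$.
\end{para}

\begin{lem}\label{lem:kernel}
For cube-free $m,n$ we have $K(m,n;a)=\sum_{e\mid(m,n)}C(m/e,n/e;a)$.
\end{lem}

\begin{proof}
Let $i=i_p=v_p(m)$ and $j=j_p=v_p(n)$. Then $K=\prod_pK(p^i,p^j;a)$. The local factor is $(\frac ap)^{i-j}$ if $p\nmid a$. If $p\mid a$, it is $|p|^i$ when $i=j<v_p(a)$, and $0$ otherwise.

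In the sum defining $C$, apply the Chinese remainder theorem, and at each $p$ rescale $x$ and $y$ by the parts of $n$ and $m$ prime to $p$. This produces the factor
\[
\prod_{p\ne p'}\bigg(\leg p{p'}\ov{\leg{p'}p}\bigg)^{i_pj_{p'}}=\langle m,n\rangle .
\]
Hence $C=\prod_pC(p^i,p^j;a)$, and it suffices to treat prime powers.

If $ij=0$, then clearly $C=K$. If $\{i,j\}=\{1,2\}$, then $C=0$, since $g(h,p)g(h,p^2)=0$ for all $h$. If $i=j\ge1$, then $C=0$ unless $a=p^ia'$, in which case
\[
C=\sum_{y\bmod p^i}\leg{y+a'}p^i\ov{\leg yp}^{\,i}=|p|^{i-1}\big(|p|1_{p\mid a'}-1\big).
\]
Thus for $i=j\ge1$ the sum over $e$ telescopes to $1_{p\nmid a}+|p|^i1_{p^{i+1}\mid a}$. For $\{i,j\}=\{1,2\}$ only $e=p$ contributes. In both cases the result is $K$.
\end{proof}

\subsection{Functional equation}
We use the following form of Tate's global functional equation \cite{Ta}.

\begin{lem}\label{lem:tate}
Let $f$ be a function on $\OO_S/(k)$, and let $\xi$ be a character of $\mathscr G$ such that $f(ua)\xi(u)=f(a)$ for all $u\in\OO_S^\times$. Then, in the sense of meromorphic continuation,
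\[
\sum_a\frac{f(a)\xi(a)}{|a|^w}=\gamma(w,\xi)\,\xi(k)\,|k|^{-w}\sum_h\frac{\hat f(h)\ov\xi(h)}{|h|^{1-w}} .
\]
The left side has polynomial growth on vertical lines. Its only possible pole is a simple one at $w=1$, with residue $1_{\xi=1}\varrho\hat f(0)/|k|$. The factor $\gamma(w,\xi)$ is holomorphic and of polynomial growth for $\Re w<1$, and $\gamma(w,1)=\zeta_F^S(w)/\zeta_F^S(1-w)$.
\end{lem}

\subsection{Two mean squares}
\begin{para}
Let $c$ be admissible. Call $a$ \emph{degenerate} if $\psi\chi_a\in\widehat R$. The degenerate $a$ are the ideals $a_*b^r$, where $a_*$ is a fixed ideal composed of primes at which $\psi$ ramifies. The symbol $\sum^\circ$ denotes a sum over non-degenerate $a$. For a test function $V$ and a length $N>0$, put
\[
A(a,e)=\sum_m\frac{c(em)}{|m|^{1/2}}\leg amV\Big(\frac{|em|}N\Big),\qquad
G(h;c,N,V)=\sum_m\frac{c(m)g(h,m)}{|m|}V^\flat\Big(\frac{|m|}N\Big),
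\]
\[
\cS(X,N;c,V)=\sideset{}{^\circ}\sum_{X/2<|a|\le X}\ \sum_{e\prec a}|A(a,e)|^2,\qquad
\cT(H,N;c,V)=\sum_{|h|\le H}|G(h;c,N,V)|^2 .
\]
Throughout, $Q=Xq$.
\end{para}

\begin{thm}\label{thm:key}
There is a constant $B'$ such that, for all admissible $c$, all test functions $V$ of frequency $t$, and all $X,N,H>0$,
\begin{align*}
\cS(X,N;c,V)&\ll\cC^{B'}\Lambda(Q)\Big(X+Q\min\Big(\frac NQ,\frac QN\Big)^\kappa\Big),\\
\cT(H,N;c,V)&\ll\cC^{B'}\Lambda(N)\big(H+(Nq)^{1-\kappa}H^\kappa\big).
\end{align*}
\end{thm}

\begin{para}\label{par:bil}
We also need a bilinear version of $\cS$. Let $c'$ be a twist of $c$ by $\widehat R$. Let $\theta(a)=\eta(a)(\frac ak)$, where $\eta\in\widehat R$, the primes of $k$ lie in $\cP$, and $c$ vanishes on their multiples. For a function $\Phi$ on $(0,\infty)^3$, put
\[
\cB(\Phi)=\sum_{m,n}\frac{c(m)\ov{c'(n)}}{|mn|^{1/2}}\sum_a\theta(a)K(m,n;a)\Phi(|m|,|n|,|a|)=\cB^\circ(\Phi)+\cB^{\deg}(\Phi).
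\]
The two terms on the right collect the non-degenerate and the degenerate $a$. Suppose that
\begin{equation}\label{eq:prod}
\Phi(x_1,x_2,x_3)=V(x_1/N)\,\ov{V'(x_2/N')}\,W_1(x_3/X)
\end{equation}
with $W_1\in C_c^\infty(0,\infty)$. Then
\[
\cB(\Phi)=\sum_a\theta(a)W_1(|a|/X)\sum_{e\prec a}A(a,e)\ov{A'(a,e)},
\]
where $A'$ is formed with $c',N',V'$. So $\cB^\circ(\Phi)$ can be bounded in terms of $\cS$ by Cauchy--Schwarz.

Let $\cB^{\rm diag}(\Phi)$ be obtained from $\cB(\Phi)$ by replacing the sum over $a$ with
\[
\Big(\lim_{x\to\infty}\frac1x\sum_{|a|\le x}\theta(a)K(m,n;a)\Big)\int_0^\infty\Phi(|m|,|n|,x_3)\,dx_3 .
\]
Since $g(0,m)=0$ for cube-free $m\ne1$, Lemma~\ref{lem:kernel} shows that $K(m,n;\cdot)$ has mean $1_{m=n}$ modulo $mn$. By Lemma~\ref{lem:tate}, the limit above has modulus at most $\varrho1_{m=n}$. For $\Phi$ as in \eqref{eq:prod}, \eqref{eq:l2} therefore gives
\begin{equation}\label{eq:diag}
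\cB^{\rm diag}(\Phi)\ll\cC^DX\Lambda(\max(N,N')).
\end{equation}
\end{para}

\section{Residues}\label{sec:res}

\subsection{The degenerate terms}
The large part of $\cB^{\deg}$ comes from a residue at $(s,s',w)=(1,1,\frac1r)$ of the Dirichlet series $\mathcal Z$ below. We show that the rest is acceptable.

\begin{lem}\label{lem:deg}
Let $X>0$, $N,N'\gg1$ and $Z=2+X+N+N'$. Suppose that the Mellin transform of $\Phi$ at $(s-\frac12,s'-\frac12,w)$ is
\[
(s+w-1-\tfrac1r)^2\,(s'+w-1-\tfrac1r)^2\,N^{s-1/2}N'^{\,s'-1/2}X^w\,\Psi(s,s',w),
\]
where $\Psi$ is holomorphic for $\Re w>0$. Suppose also that
\[
|w(rw-1)\zeta_F^S(rw)\Psi(s,s',w)|\le\mathcal N\,(1+|s|+|s'|+|w|)^{-D_0}
\]
for $\frac12\le\Re s,\Re s'\le2$ and $0<\Re w\le2$, with $D_0$ large in terms of $F$ and $\pi$. Then
\[
\cB^{\deg}(\Phi)\ll\mathcal N\,2^{D|\cP|}\big(Z^{9/10}+\sqrt{NN'}\,\Lambda(Z)\big).
\]
\end{lem}

\begin{proof}
We must integrate the Mellin transform against
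\[
\mathcal Z(s,s',w)=\sum_{m,n}\frac{c(m)\ov{c'(n)}}{|m|^s|n|^{s'}}\sum_b\frac{\theta(a_*b^r)K(m,n;a_*b^r)}{|a_*b^r|^w}
\]
over $\Re s=\Re s'=1.1$ and $\Re w=1$. Put $\psi_0=\psi\chi_{a_*}\in\widehat R$, and define $\psi_0'$ similarly from $c'$. Then
\[
\mathcal Z=\theta(a_*)|a_*|^{-w}\,\zeta_F^S(rw)\,L^S(s,\pi\otimes\psi_0)\,L^S(s',\wt\pi\otimes\ov{\psi_0'})\prod_pE_p .
\]
In the regions used below, $E_p$ is bounded by an absolute constant for $p\in\cP$. For $p\notin\cP$, put $x=\psi_0(p)|p|^{-s}$, $x'=\ov{\psi_0'(p)}|p|^{-s'}$ and $y=|p|^{-rw}$. Then $E_p$ is the product of the two inverse local $L$-factors with
\[
(1-y)\Big(\sum_{i\le2}\lambda(p^i)x^i\Big)\Big(\sum_{j\le2}\ov{\lambda(p^j)}x'^j\Big)+y\sum_{i\le2}|\lambda(p^i)|^2(|p|xx')^i .
\]
For $\Re s,\Re s'\ge0.6$ and $\Re w\ge0$, this gives
\begin{equation}\label{eq:Ep}
E_p=1+O\Big(|p|^{-6/5}+|y|\,\big||\lambda(p)|^2|p|xx'-\lambda(p)x-\ov{\lambda(p)}x'\big|+|y|\,|p|^2|xx'|^2\Big).
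\end{equation}
So the product converges absolutely if, in addition, $r\Re w\ge\frac12$ and $r\Re w+\Re(s+s')>2$.

Move $w$ to $\Re w=1/(2r)$. In the residue at $w=1/r$, the factors $(s-1)^2(s'-1)^2$ cancel any poles of the $L$-functions. There we move $s$ and $s'$ to real part $0.6$, and obtain a contribution of size $X^{1/r}(NN')^{0.1}$.

In the remaining integral, move $s$ to $\Re s=0.6$. If there is a pole at $s=1$, write its residue as an integral over the circle $|s-1|=\delta$, with $\delta=1/(100r\log Z)$, and in this term move $s'$ to $\Re s'=0.6$. The integrals that contain a line of real part $0.6$ have size at most $Z^{1/6+0.7}\log Z\ll Z^{9/10}$.

What remains is the double residue at $s=s'=1$. It occurs only if $\nu=4$ and $\psi_0=\psi_0'=1$. On the circles $|s-1|=|s'-1|=\delta$ we have
\[
4|p|xx'-2x-2x'\ll\delta\,|p|^{-1+2\delta}\log|p| .
\]
By \eqref{eq:Ep}, the product over $p\notin\cP$ is then bounded for $\Re w\ge\delta$. Move $w$ to $\Re w=\delta$. The two $L$-functions are $O(\delta^{-2})$ each, the two circles have length $O(\delta)$ each, and $|w|^{-1}\le\delta^{-1}$. This term therefore has size $\delta^{-3}\sqrt{NN'}$, as required.
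\end{proof}

\section{Functional equations and the mean square bounds}\label{sec:ind}

\subsection{The constants $\cK$ and $\cL$}
\begin{para}
We now prove Theorem~\ref{thm:key}. Let $B'\ge B$ be large exponents, to be chosen in \S\ref{sec:close}. Fix $N_0\ge1$, and put $\Delta(x)=\Lambda(x)(1+x/N_0)^{10}$. This function is increasing, and $\Delta(xy)\ll y^{13}\Delta(x)$ for $y\ge1$. Let $\cK,\cL\ge1$ be the least constants such that
\begin{align}
\cS(X,N;c,U_t)&\le\cK\,\cC^{B'}\Delta(Q)\big(X+Q\min(N/Q,Q/N)^\kappa\big),\label{eq:K}\\
\cT(H,N;c,U_t)&\le\cL\,\cC^{B}\Delta(N)\big(H+(Nq)^{1-\kappa}H^\kappa\big)\label{eq:L}
\end{align}
for all $c,t,X,N,H$.

Both constants are finite. Indeed, $\cT\ll\cC^DHN^2$ trivially. Also $\cS\ll\cC^DXQ^3$, by Mellin inversion on the critical line, the factorization \eqref{eq:fact} below, and the convexity bound. We shall bound $\cK$ and $\cL$ independently of $N_0$. No implied constant in this section depends on $N_0$, $\cK$ or $\cL$.

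By \eqref{eq:frame} and Minkowski's inequality, \eqref{eq:K} and \eqref{eq:L} hold up to a constant factor for all test functions of frequency $t$. Adding the primes of $e$ to $\cP$ costs a factor $O(1)^{\omega(e)}$. Changing $t$ to $t'$ costs at most $(1+|t-t'|)^{B'}$, which will always be absorbed by a rapidly decreasing Mellin transform.
\end{para}

\subsection{From $\cS$ to $\cT$}

\begin{lem}\label{lem:poisson}
Let $c'=c$, and let $\Phi$ be as in \eqref{eq:prod}, with $V,V'$ of frequency $t$ and $X\ge1$. Put $M=\max(N,N')$. Then for every $J\ge2$,
\begin{multline*}
\cB^\circ(\Phi)-\cB^{\rm diag}(\Phi)\ll\cC^D\Delta(Q)\Big(1+\frac MQ\Big)^{14}\\
\times\bigg\{(J|k|)^D\cL\,\cC^B\,Q\Big(\frac MQ\Big)^\kappa+J^{-1/10}\cK\,\cC^{B'}\Big(X+Q\Big(\frac MQ\Big)^\kappa\Big)\bigg\}.
\end{multline*}
\end{lem}

\begin{proof}
We may assume that $N,N'\gg1$. Put $\beta=\frac12+\frac1r\le\frac56$. For $j=1,2$, let
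\[
\sD_j=x_j\frac\partial{\partial x_j}+x_3\frac\partial{\partial x_3}+\beta .
\]
Let $\delta_j(u)$ be the operator that replaces $(x_j,x_3)$ by $(ux_j,ux_3)$ and multiplies by $u^\beta$. These operators commute, and $u\frac d{du}\delta_j(u)=\sD_j\delta_j(u)$. Put $E_j=\delta_j(J)(1-(\log J)\sD_j)$. Integration by parts gives
\[
1-E_j=\sD_j^2\int_1^J\delta_j(u)\log u\,\frac{du}u .
\]
We decompose $\Phi=(E_1+E_2-E_1E_2)\Phi+(1-E_1)(1-E_2)\Phi$.

\emph{The dilated terms.} The function $E_1\Phi$ is a combination of $O(1)$ products \eqref{eq:prod} with parameters $(N/J,N',X/J)$ and coefficients $\ll\cC^DJ^\beta\log J$. By Cauchy--Schwarz, \eqref{eq:K} and \eqref{eq:diag}, its contribution to $\cB^\circ-\cB^{\rm diag}$ is
\[
\ll\cC^D\cK\,\cC^{B'}\Delta(Q+M)\,J^\beta\log J\,\Big(\frac XJ+\frac QJ\Big(\frac{MJ}Q\Big)^\kappa\Big).
\]
This is acceptable, since $\beta-1+\kappa\le-\frac2{15}$. The same applies to $E_2\Phi$. For $E_1E_2\Phi$ the parameters are $(N/J,N'/J,X/J^2)$ and the saving is larger.

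\emph{The main piece.} The function $(1-E_1)(1-E_2)\Phi$ is an integral, of total mass $O(J^2)$, of functions $\Phi_0=\sD_1^2\sD_2^2\Phi$ formed with smaller parameters. It therefore suffices to prove, for all $X>0$, that
\begin{align}
\cB^{\deg}(\Phi_0)&\ll\cC^D\big((2+X+M)^{9/10}+M\Lambda(X+M)\big),\label{eq:p1}\\
\cB(\Phi_0)-\cB^{\rm diag}(\Phi_0)&\ll(\cC|k|)^D\cL\,\cC^B\Delta(M)\big(M+Q^{1-\kappa}M^\kappa\big).\label{eq:p2}
\end{align}
Indeed, the right sides increase with $X$ and $M$, and for $X\ge1$ they fit into the stated bound. Estimate \eqref{eq:p1} is a case of Lemma~\ref{lem:deg}.

For \eqref{eq:p2}, expand $K$ by Lemma~\ref{lem:kernel} and replace $m,n$ by $em,en$. Apply Mellin inversion in $x_3$, and move the line to $\Re w=-1$. The pole at $w=1$ gives $\cB^{\rm diag}(\Phi_0)$. Now apply Lemma~\ref{lem:tate} to $f(a)=C(m,n;a)(\frac ak)$ with modulus $mnk$. The character $\xi$ equals $\eta$ on $R$, and on $\mathscr U$ it is determined by $[m]$, $[n]$ and $[k]$. By the Chinese remainder theorem, up to a unimodular function of these classes,
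\[
\hat f(h)=\leg km\leg mk\,g(h,k)\,g(h,m)\,\ov{g(h,n)} .
\]
We also have
\[
x^{1/2-w}\Big(x\frac d{dx}-w+\beta\Big)^2V=(x^{1/2-w}V)^\flat .
\]
Split $m$ and $n$ into classes, and put $H_e=|k|NN'/(|e|^2X)$. The left side of \eqref{eq:p2} becomes a sum over $e$ of $O(1)$ expressions
\begin{multline*}
\frac X{\sqrt{NN'}}\sum_h\frac{\alpha(h)}{2\pi i}\int\wt{W_1}(w)\gamma(w,\xi)\Big(\frac{|h|}{H_e}\Big)^{w-1}\\
\times G\Big(h;c_e,\frac N{|e|},x^{1/2-w}V\Big)\,\ov{G\Big(h;c_e',\frac{N'}{|e|},x^{1/2-\bar w}V'\Big)}\,dw .
\end{multline*}
Here $|\alpha(h)|\le1$. The sequences $c_e,c_e'$ are admissible twists of $\partial_ec$, whose parameter $q$ is at most $q|k|$.

Split $h$ into dyadic ranges. Use the line $\Re w=1-\kappa/2$ for $|h|\le H_e$, and the line $\Re w=-1$ otherwise. By Cauchy--Schwarz and \eqref{eq:L}, the sum over these ranges converges geometrically away from $H_e$. Finally,
\[
\frac XN\Big(H_e+\Big(\frac{Nq|k|}{|e|}\Big)^{1-\kappa}H_e^\kappa\Big)\le\frac{|k|}{|e|^{1+\kappa}}\big(N'+Q^{1-\kappa}N'^\kappa\big),
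\]
and the same holds with $N$ and $N'$ interchanged. Since $\sum_eO(1)^{\omega(e)}|e|^{-1-\kappa}$ converges, \eqref{eq:p2} follows.
\end{proof}

Put $\Theta=J^D\cL\,\cC^B+J^{-1/10}\cK\,\cC^{B'}$. Take $\theta=1$, $N'=N$, $V'=V$, and $W_1\ge1_{[1/2,1]}$. The lemma and \eqref{eq:diag} then give, for all $X,N$ and $J\ge2$,
\begin{equation}\label{eq:short}
\cS(X,N;c,V)\ll\cC^D\,\Theta\,\Delta(Q)\Big(X+Q\Big(\frac NQ\Big)^\kappa\Big)\Big(1+\frac NQ\Big)^{14}.
\end{equation}

\subsection{Long sums}

\begin{lem}\label{lem:long}
For $N\ge Q$ and $J\ge2$,
\[
\cS(X,N;c,U_t)\ll\cC^D\,\Theta\,\Delta(Q)\big(X+Q(Q/N)^\kappa\big).
\]
\end{lem}

\begin{proof}
\emph{A self-dual subfamily.} Let $\psi_1$ be a Hecke character, let $\cP_1$ be the set of primes of $I$ at which it ramifies, and put $q_1=q(\psi_1)$ and $Q_1=X_1q_1$. Consider
\[
\cS_1(N_1)=\sideset{}{^\circ}\sum_{X_1/2<|a_1e_1^2|\le X_1}|\lambda(e_1)|^2\,\Big|\sum_m\frac{\lambda(m)\chi(m)}{|m|^{1/2}}U_t\Big(\frac{|e_1m|}{N_1}\Big)\Big|^2,\qquad\chi=\psi_1\chi_{a_1e_1^2}.
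\]
Here $a_1e_1$ is square-free and prime to $\cP_1$. Since $r\ge3$, we have $q(\chi)=q_1|a_1e_1|$. Let $\cC_1$ and $\Theta_1$ be formed with $\cP_1$.

Write $m=km'$, with $k$ cube-full and $m'$ cube-free and prime to $k$. The series $\sum_kO(1)^{\omega(k)}\tau(k)|k|^{-1/2}$ over cube-full $k$ converges. So Minkowski's inequality shows that $\cS_1(N_1)$ satisfies \eqref{eq:short}, with parameters $X_1,N_1,Q_1$. The same is true for any test function of frequency $t$ in place of $U_t$. We claim that, for all $N_1$,
\begin{equation}\label{eq:S1}
\cS_1(N_1)\ll\cC_1^D\,\Theta_1\,\Delta(Q_1)\big(X_1+Q_1(Q_1/N_1)^\kappa\big).
\end{equation}

For $N_1\le Q_1$ this follows from \eqref{eq:short}. Let $N_1>Q_1$. The $L$-function of $\pi\otimes\chi$ is entire, so by \eqref{eq:FE} the sum over $m$ equals
\[
\epsilon(\chi)\sum_m\frac{\ov{\lambda(m)\chi(m)}}{|m|^{1/2}}\,\frac1{2\pi i}\int_{(-2)}\wt{U_t}(z)\,\gamma_\chi(\tfrac12+z)\Big(\frac{|e_1m|\,N_1}{q_1^2\,|a_1e_1^2|^2}\Big)^zdz .
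\]
Put $N^*=Q_1^2/N_1<Q_1$. Insert the partition $U(|e_1m|/N')$, with $N'$ dyadic. Use the line $\Re z=\frac14$ if $N'\le N^*$, and the line $\Re z=-20$ otherwise.

For fixed $z$ we obtain the conjugate of a sum of the original shape, of length $N'$ and frequency $-\Im z$. It is multiplied by a scalar that is
\[
\ll|\wt{U_t}(z)|\,(1+|z|)^D(N'/N^*)^{\Re z},
\]
uniformly in $a_1$ and $e_1$. The function $\wt{U_t}$ decreases rapidly away from $\Im z=-t$. Minkowski's inequality and \eqref{eq:short} now give \eqref{eq:S1}.

\emph{The general case.} Given $e\prec a$, let $a_1$ and $e_1$ be the products of the primes $p\notin\cP$ for which $(v_p(a),v_p(e))$ equals $(1,0)$ and $(2,1)$ respectively. Write $a=a_0a_1e_1^2$ and $e=e_0e_1$. Put $\psi_1=\psi\chi_{a_0}$, and define $\chi$ as above. Comparing Euler factors, we find
\begin{equation}\label{eq:fact}
\sum_m\frac{c(em)}{|m|^s}\leg am=\lambda(e_1)\,L^S(s,\pi\otimes\chi)\sum_k\frac{\alpha(k)}{|k|^s}.
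\end{equation}
The last series is a product of polynomials of degree at most $4$ in $|p|^{-s}$, with absolutely bounded coefficients. For $p\notin\cP$ with $p\nmid a_0$, the polynomial is $1+O(|p|^{-3\Re s})$. Hence $|\alpha(k)|\le\alpha^*(k)$, where $\alpha^*$ does not depend on $a_1,e_1$, and
\[
\sum_k\alpha^*(k)|k|^{-2/5}\ll2^{D(|\cP|+\omega(a_0))}.
\]

Fix $a_0$ and $e_0$, and put $u=|a_0/\rad a_0|$. Then $|e_0|\le u$, $X_1=X/|a_0|$ and $Q_1\le Q/u$. Apply Minkowski's inequality in $k$, and then \eqref{eq:S1} with $N_1=N/|e_0k|$. The terms with this pair $(a_0,e_0)$ contribute
\[
\ll O(1)^{\#\{p\mid a_0,\ p\notin\cP\}}\,\cC^D\,\Theta\,\Delta(Q)\bigg(\frac X{|a_0|}+\frac Qu\Big(\frac QN\Big)^\kappa\Big(\frac{|e_0|}u\Big)^\kappa\bigg).
\]
We may assume that $e_0$ is cube-free. If $p\mid a_0$ and $p\notin\cP$, then either $v_p(a_0)\ge3$, or $v_p(a_0)=2$ and $p\nmid e_0$. So the sum over $(a_0,e_0)$ is an Euler product whose factors are $1+O(|p|^{-1-\kappa})$ for $p\notin\cP$, and are absolutely bounded for $p\in\cP$. This proves the lemma.
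\end{proof}

\subsection{From $\cT$ to $\cS$}
The point of the next bound is that the term $H$ carries neither $\cK$ nor $\cL$.

\begin{lem}\label{lem:back}
For all $H$ and $N$,
\[
\cT(H,N;c,U_t)\ll\cC^D\Delta(N)\Big\{H+\big(\cL\,\cC^B+\cK\,\cC^{B'}\big)(Nq)^{1-\kappa}H^\kappa\Big\}.
\]
\end{lem}

\begin{proof}
We may assume that $N\ge\frac12$. The terms with $|h|\le2Nq$ are covered by \eqref{eq:L}. By a dyadic partition and Cauchy--Schwarz, it suffices to bound $\sum_hU(|h|/H)|G(h)|^2$ when $y=H/(Nq)\ge1$ and $c$ is restricted to one class.

For $m,n$ in the same class we have $\langle m,n\rangle=1$, and $C(m,n;\cdot)$ and $K(m,n;\cdot)$ are invariant under units. Let $Z_C$, $Z_K$ and $Z_g$ be the Dirichlet series over $I$ of these two functions and of $h\mapsto g(h,m)\ov{g(h,n)}$. Put $\gamma(w)=\gamma(w,1)$. Lemma~\ref{lem:tate} gives
\[
Z_g(w;m,n)=\gamma(w)|mn|^{1-w}Z_C(1-w;m,n).
\]
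By M\"obius inversion in Lemma~\ref{lem:kernel}, $C(m,n;\cdot)=\sum_{d\mid(m,n)}\mu(d)K(m/d,n/d;\cdot)$. For $|d|>y$ we expand $K$ again in terms of $C$. With $\mu_y(f)=\sum_{d\mid f,\,|d|>y}\mu(d)$, we obtain
\begin{multline}\label{eq:two}
Z_g(w;m,n)=\sum_{\substack{d\mid(m,n)\\|d|\le y}}\mu(d)\,\gamma(w)|mn|^{1-w}Z_K\Big(1-w;\frac md,\frac nd\Big)\\
+\sum_{\substack{f\mid(m,n)\\|f|>y}}\mu_y(f)\,|f|^{2-2w}Z_g\Big(w;\frac mf,\frac nf\Big).
\end{multline}
We integrate this against $\wt U(w)H^w$ on $\Re w=2$ and sum over $m,n$.

The second sum in \eqref{eq:two} contributes
\[
\sum_{|f|>y}\mu_y(f)\sum_hU\big(|hf^2|/H\big)\,\big|G(h;\partial_fc,N/|f|,U_t)\big|^2 .
\]
By \eqref{eq:L}, this is
\[
\ll\cL\,\cC^B\Delta(N)\sum_{|f|>y}O(1)^{\omega(f)}\tau(f)\Big(\frac H{|f|^2}+\frac{(Nq)^{1-\kappa}H^\kappa}{|f|^{1+\kappa}}\Big)
\ll\cL\,\cC^B\Delta(N)(Nq)^{1-\kappa}H^\kappa .
\]

By Lemma~\ref{lem:kernel}, the term indexed by $d$ in \eqref{eq:two} equals
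\[
\mu(d)\sum_e|de|^{2-2w}Z_g\Big(w;\frac m{de},\frac n{de}\Big).
\]
Its only pole is at $w=1$, with residue $\mu(d)\varrho K(m/d,n/d;0)=\mu(d)\varrho|m/d|1_{m=n}$. By \eqref{eq:l2}, these residues contribute
\[
\ll\cC^DH\Lambda(N)\sum_dO(1)^{\omega(d)}|d|^{-2}\ll\cC^DH\Lambda(N).
\]
Move the line to $\Re w=-1$ and replace $w$ by $1-w$. Put $X=N^2/H$, so that $Q=N/y\le N$. What remains of the term $d$ is $\mu(d)\frac H{N|d|}\cB(\Phi)$, formed with $\theta=1$, the sequence $\partial_dc$, and
\[
\Phi=\frac1{2\pi i}\int_{(2)}\wt U(1-w)\,\gamma(1-w)\Big(\frac X{x_3}\Big)^w(y_1y_2)^{w-1/2}\,U_t^\flat(y_1)\,\ov{U_t^\flat(y_2)}\,dw,\qquad y_j=\frac{|d|x_j}N .
\]
It vanishes unless $|d|\le2N$.

To bound $\cB^\circ(\Phi)$, split $a$ into dyadic ranges. Use $\Re w=\frac12$ for $|a|\le X$, and $\Re w=20$ otherwise. Cauchy--Schwarz and \eqref{eq:K} give
\[
\cB^\circ(\Phi)\ll O(1)^{\omega(d)}\cC^D\cK\,\cC^{B'}\Delta(N)\,Q .
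\]
We have $HQ/N=Nq$ and $\sum_{|d|\le y}O(1)^{\omega(d)}|d|^{-1}\ll y^\kappa$. So these terms are acceptable.

To bound $\cB^{\deg}(\Phi)$, we use Lemma~\ref{lem:deg} with both lengths equal to $N/|d|$. The required polynomial factors are present, because the Mellin transform of $V^\flat$ is $(z-\frac1r)^2\wt V(z)$. It remains to check the growth condition near $\Re w=0$. Up to an exponential factor,
\[
\gamma(1-w)=\Big(\frac{\Gamma(w)}{\Gamma(1-w)}\Big)^{[F:\mathbf Q]/2}\prod_{v\in S\text{ finite}}\frac{1-q_v^{w-1}}{1-q_v^{-w}} .
\]
The denominators $1-q_v^{-w}$ divide the factors $1-q_v^{-rw}$ of $\zeta_F^S(rw)$. Also $\zeta_F$ vanishes to order $[F:\mathbf Q]/2-1$ at $0$. Hence $w(rw-1)\zeta_F^S(rw)\gamma(1-w)$ has polynomial growth, uniformly for $0<\Re w\le2$. The lemma gives
\[
\cB^{\deg}(\Phi)\ll O(1)^{\omega(d)}\cC^D\big(N^{9/10}+N\Lambda(N)/|d|\big).
\]
After multiplying by $H/(N|d|)$ and summing over $|d|\le2N$, this is $\ll\cC^DH\Lambda(N)$.
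\end{proof}

\subsection{Inflation}
For cube-free $k$, put $c_k(m)=c(km)(\frac km)(\frac mk)$. By reciprocity this sequence is admissible, and its parameter $q$ is at most $q|\rad k|$. So the product $Nq$ does not increase when $(c,N)$ is replaced by $(c_k,N/|k|)$. In this subsection we omit the test function $U_t$ from the notation.

\begin{lem}\label{lem:infl}
For $H\le H'$, with $k$ and $k'$ running over cube-free ideals,
\[
\cT(H,N;c)\ll\Big(\frac H{H'}\Big)^{1/r}\sum_{k,k'}|\rad k|^{-2+2\kappa}\,|\rad k'|^{-1+\kappa}\;\cT\Big(\frac{H'}{|\rad k'|^r},\frac N{|kk'|};(c_k)_{k'}\Big).
\]
\end{lem}

\begin{proof}
By \eqref{eq:gauss}, $G(hb^r;c,N)$ is the part of $G(h;c,N)$ with $(m,b)=1$. Inclusion--exclusion gives the first identity below. Sorting $m$ by its largest divisor $k$ composed of primes of $b$ gives the second:
\begin{align}
G(hb^r;c,N)&=\sum_{\rad k\mid b}\mu(\rad k)\frac{g(h,k)}{|k|}\,G(h;c_k,N/|k|),\label{eq:i1}\\
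G(h;c,N)&=\sum_{\rad k\mid b}\frac{g(h,k)}{|k|}\,G(hb^r;c_k,N/|k|).\label{eq:i2}
\end{align}
For given $h$ and $\rad k$, at most one cube-free $k$ has $g(h,k)\ne0$. Put $\sigma(b)=\prod_{p\mid b}(1+|p|^{-\kappa})$. By Cauchy--Schwarz and \eqref{eq:gauss}, in both identities the squared modulus of the left side is at most
\[
\sigma(b)\sum_{\rad k\mid b}|\rad k|^{-1+\kappa}|G(\cdots)|^2,
\]
with the corresponding $G$ from the right side.

Define
\[
\cT^*(H,N;c)=\sum_{\substack{|h|\le H\\h\ r\text{-th power-free}}}\Big(\frac H{|h|}\Big)^{1/r}|G(h;c,N)|^2 .
\]
Clearly $\cT^*(H,N;c)\le(H/H')^{1/r}\cT^*(H',N;c)$.

For square-free $\ell$, the sum of $\sigma(b)$ over the multiples $b$ of $\ell$ with $|b|\le x$ is $\ll2^{\omega(\ell)}x/|\ell|$. So \eqref{eq:i1} gives
\[
\cT(H,N;c)\ll\sum_k|\rad k|^{-2+2\kappa}\,\cT^*(H,N/|k|;c_k).
\]

In the other direction, for a suitable constant $C_0$ and every $x\ge1$, there are $\gg x$ ideals $b$ with $|b|\le x$ and $\sigma(b)\le C_0$. Take $x=(H'/|h|)^{1/r}$, and sum the inequality coming from \eqref{eq:i2} over these $b$. Write $b=b'\rad k$. Then $G(hb^r;c_k,\cdot)=G(hb'^r;c_k,\cdot)$, since $c_k$ is supported on ideals prime to $k$. The ideals $hb'^r$ are distinct. Hence
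\[
\cT^*(H',N;c)\ll\sum_k|\rad k|^{-1+\kappa}\,\cT\big(H'/|\rad k|^r,N/|k|;c_k\big).
\]
The three inequalities together prove the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:key}}\label{sec:close}
Fix $D\ge1$ at least as large as all the exponents so denoted above. Put
\[
D'=D+10D^2,\qquad B=D+2r(D+D'),\qquad B'=B+D'.
\]

Use \eqref{eq:short} for $N\le Q$ and Lemma~\ref{lem:long} for $N\ge Q$. They show that \eqref{eq:K} holds with $\cK\,\cC^{B'}$ replaced by
\[
C_1\cC^D\big(J^D\cL\,\cC^B+J^{-1/10}\cK\,\cC^{B'}\big),
\]
for some constant $C_1\ge1$ and every $J\ge2$. Choose $J=(2C_1\cC^D)^{10}$. We obtain $\cK\le O(\cL)+\cK/2$, and hence $\cK\ll\cL$.

Next, insert Lemma~\ref{lem:back} into Lemma~\ref{lem:infl}. Shortening $H'$ by $|\rad k'|^r$ gains a factor $|\rad k'|^{-r\kappa}$, so the sum over $k,k'$ converges. Therefore
\[
\cT(H,N;c,U_t)\ll\cC^D\Delta(N)\Big(\frac H{H'}\Big)^{1/r}\big\{H'+\cL\,\cC^{B'}(Nq)^{1-\kappa}H'^\kappa\big\}.
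\]
Take $H'=P\max(H,Nq)$ with $P\ge1$. Since $\kappa<1/r$, this shows that \eqref{eq:L} holds with $\cL\,\cC^B$ replaced by
\[
C_2\cC^D\big(P+P^{\kappa-1/r}\cL\,\cC^{B'}\big),
\]
for some constant $C_2\ge1$. We have $1/r-\kappa>1/(2r)$, and we choose $P=(2C_2\cC^{D+D'})^{2r}$. This gives $\cL\le O(1)+\cL/2$.

Thus $\cK,\cL\ll1$ uniformly in $N_0$. Letting $N_0\to\infty$ proves the theorem. \qed

\medskip
From now on, Lemma~\ref{lem:poisson} may be used with $\Delta=\Lambda$ and $\cK,\cL\ll1$. The exponents $B$ and $B'$ are now fixed, and we allow $D$ to exceed them.

\section{Sieving}\label{sec:sieve}

\subsection{The mean square over square-free ideals}
\begin{para}
Let $X$ be large, and put
\[
Y=\exp\big((\log\log X)^3\big),\qquad M=X/Y .
\]
Let $V_0(x)=\sum_{j\le0}U(x/2^j)$. This function equals $1$ on $(0,1]$ and vanishes on $[2,\infty)$. For $\psi\in\widehat R$, $0\le\sigma\le\frac14$ and $t\in\mathbf R$, put
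\[
V(x)=V_0(x/M)\,(x/X)^\sigma x^{-it},\qquad A_a(\sigma,t)=\sum_m\frac{\lambda(m)\psi(m)}{|m|^{1/2}}\leg amV(|m|),
\]
\[
\Sigma(\sigma,t)=\sum_{m/n\in F^{\times r}}\frac{\lambda(m)\ov{\lambda(n)}}{|mn|^{1/2}}\,V(|m|)\ov{V(|n|)}\prod_{p\mid mn}\frac{|p|}{|p|+1}.
\]
\end{para}

\begin{prop}\label{prop:sieve}
For $\eta\in\widehat R$,
\[
\sum_a\mu^2(a)\eta(a)W\Big(\frac{|a|}X\Big)|A_a(\sigma,t)|^2=1_{\eta=1}\frac{\varrho\wt W(1)}{\zeta_F^S(2)}X\,\Sigma(\sigma,t)
+O\big((1+|t|)^DX\Lambda(X)\log\log X\big).
\]
\end{prop}

\begin{proof}
We omit powers of $1+|t|$.

\emph{Reduction to cube-free variables.} Open the square, with variables $m$ and $n$. Let $k$ and $k'$ be the parts of $m$ and $n$ supported on the primes $p$ with $p^3\mid m$ or $p^3\mid n$. The sum of $O(1)^{\omega(kk')}\tau(k)\tau(k')|kk'|^{-2/5}$ over all such pairs converges.

Let $c$ be the restriction of $\lambda\psi$ to cube-free ideals prime to $kk'$, and let $\theta(a)=\eta(a)(\frac ak)(\frac a{k'})^{r-1}$. The terms with given $k,k'$ contribute $\lambda\psi(k)\ov{\lambda\psi(k')}|kk'|^{-1/2}$ times
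\begin{equation}\label{eq:kk}
\sideset{}{^\circ}\sum_a\mu^2(a)\,\theta(a)\,W\Big(\frac{|a|}X\Big)\sum_{e\prec a}A(a,e)\ov{A'(a,e)} .
\end{equation}
Here $A$ and $A'$ are formed with $c$ and with the weights $V(|k|\,\cdot)$ and $V(|k'|\,\cdot)$. We have used that $e=1$ when $a$ is square-free. Each of the two weights is a sum of $O(\log X)$ dyadic pieces, which are test functions of frequency $-t$.

\emph{Ideals with a square factor.} Let $\ell$ be square-free, and suppose that $\ell^2\mid a$ and $e\prec a$. We may assume that $e$ is cube-free. The $\ell$-part of $e$ is then $e_1e_2^2$ with $e_1e_2\mid\ell$, and $a=\ell^2e_2a'$ with $a'$ unrestricted. So the terms of a form $\cB^\circ$ with $\ell^2\mid a$ make up $3^{\omega(\ell)}$ forms of the same kind in the variable $a'$, multiplied by scalars of modulus at most $1$. Their sequences are
\[
m\mapsto c(e_1e_2^2m)\leg{\ell^2e_2}m,
\]
so they have $q\le|\ell|$, and $X$ is replaced by $X/|\ell^2e_2|$. Apply Theorem~\ref{thm:key} to each dyadic piece, and use Minkowski's inequality. This gives
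\begin{equation}\label{eq:tail}
\sideset{}{^\circ}\sum_{\substack{|a|\asymp X\\\ell^2\mid a}}\ \sum_{e\prec a}|A(a,e)|^2\ll O(1)^{\omega(\ell kk')}X\Lambda(X)\Big(\frac{(\log X)^2}{|\ell|^2}+\frac1{|\ell|}\Big),
\end{equation}
and the same bound for $A'$. The last term has no logarithm because the second term in Theorem~\ref{thm:key} decays geometrically on both sides of its peak.

\emph{The sieve.} Put $z=(\log X)^3$ and $\Pi=\prod_{|p|\le z}p$. Put $J=Y^\delta$ and $L=Y^{\delta^2}$, with $\delta>0$ small and fixed. By \eqref{eq:tail} with $\ell=1$, the pairs with $|kk'|>L$ are negligible. In \eqref{eq:kk} we write
\[
\mu^2(a)=\sum_{\ell\mid\Pi,\ \ell^2\mid a}\mu(\ell)+O\Big(\sum_{|p|>z,\ p^2\mid a}1\Big).
\]
By Cauchy--Schwarz and \eqref{eq:tail}, the error contributes
\[
\ll O(1)^{\omega(kk')}X\Lambda(X)\sum_{z<|p|\le X}\Big(\frac{(\log X)^2}{|p|^2}+\frac1{|p|}\Big)\ll O(1)^{\omega(kk')}X\Lambda(X)\log\log X .
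\]
The terms with $\ell\mid\Pi$ and $|\ell|>L$ are negligible by \eqref{eq:tail} and Rankin's trick:
\[
\sum_{\ell\mid\Pi,\ |\ell|>L}\frac{O(1)^{\omega(\ell)}}{|\ell|}\ll L^{-1/\log z}(\log z)^{O(1)}\ll(\log X)^{-100}.
\]

For $|\ell|\le L$ and $|kk'|\le L$, apply Lemma~\ref{lem:poisson} to each pair of dyadic pieces. Their lengths are $O(X/Y)$, while $X/L^3\le Q\le X$. If $\delta$ is small enough, the total error is
\[
\ll XL^{O(1)}\big(J^DY^{-\kappa}+J^{-1/10}\big)\ll XY^{-\delta/20}.
\]

\emph{The diagonal.} By \eqref{eq:l2} and \S\ref{par:bil}, the diagonal term attached to $\ell,k,k'$ is
\[
\ll O(1)^{\omega(\ell kk')}X(\log X)^\nu|\ell|^{-2}.
\]
Every omitted $\ell$ has $|\ell|>z$. So we may extend the sum of the diagonal terms to all square-free $\ell$ and all pairs $k,k'$, with an error $O(X(\log X)^\nu z^{-1/2})$. The result is
\[
X\wt W(1)\sum_{m,n}\frac{\lambda\psi(m)\ov{\lambda\psi(n)}}{|mn|^{1/2}}V(|m|)\ov{V(|n|)}\ \lim_{x\to\infty}\frac1x\sum_{|a|\le x}\mu^2(a)\eta(a)\leg am\ov{\leg an}.
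\]
By reciprocity, the limit vanishes unless $\eta=1$ and $m/n$ is an $r$-th power. In that case $\psi(m)=\psi(n)$, and the limit is $\varrho\,\zeta_F^S(2)^{-1}\prod_{p\mid mn}|p|/(|p|+1)$.
\end{proof}

\subsection{The main term}

\begin{lem}\label{lem:main}
Uniformly in $t$,
\[
\frac{2\varrho\wt W(1)}{\zeta_F^S(2)}\,\Sigma(0,t)=\mathfrak c_\pi(t)(\log X)^\nu+O(\Lambda(X)\log Y).
\]
For $\sigma>0$ we have $\Sigma(\sigma,t)\ll\Lambda(X)/\sigma$.
\end{lem}

\begin{proof}
Comparing Euler factors, and using $r\ge3$, we have
\[
\sum_{m/n\in F^{\times r}}\frac{\lambda(m)\ov{\lambda(n)}}{|m|^s|n|^{s'}}\prod_{p\mid mn}\frac{|p|}{|p|+1}=L^S(s+s',\pi\times\wt\pi)\sum_{m,n}\frac{\alpha(m,n)}{|m|^s|n|^{s'}},
\]
where the last series converges absolutely for $\Re s,\Re s'>\frac13$. Its value at $(\frac12+it,\frac12-it)$ is the Euler product in \eqref{eq:const}. Hence
\[
\Sigma(\sigma,t)=\sum_{m,n}\frac{\alpha(m,n)}{|mn|^{1/2}}\sum_d\frac{\lambda^*(d)}{|d|}V(|dm|)\ov{V(|dn|)} .
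\]
By \eqref{eq:RS}, the inner sum is $O(\Lambda(X)/\sigma)$ for $\sigma>0$. For $\sigma=0$ and $|mn|\le X$ it is
\[
|m/n|^{-it}\,\frac{R_\pi}{\nu!}(\log X)^\nu+O\big(\Lambda(X)\log(Y|mn|)\big).
\]
The terms with $|mn|>X$ are negligible. Summing over $m$ and $n$ proves the lemma.
\end{proof}

\section{Proof of the main theorems}\label{sec:end}

\subsection{Splitting the $L$-function}
\begin{para}
Fix a class in $R$. Let $\psi\in\widehat R$ be the character attached to it in \S\ref{par:chars}. For square-free $a$ in this class with $|a|\asymp X$, put
\[
L(s)=L^S(s,\pi\otimes\psi\chi_a),\qquad\omega_a(s)=\epsilon(\psi\chi_a)\,|a|^{1-2s}\gamma_{\psi\chi_a}(s).
\]
The factor $\gamma_{\psi\chi_a}$ is the same for all these $a$. We write $\|\cdot\|$ for the $\ell^2$-norm over these $a$ with weight $W(|a|/X)$. We detect the class by the characters $\eta\in\widehat R$. Proposition~\ref{prop:sieve} and Lemma~\ref{lem:main} then give
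\begin{align}
2\|A_a(0,t)\|^2&=|R|^{-1}\mathfrak c_\pi(t)X(\log X)^\nu+O\big((1+|t|)^DX\Lambda(X)\log Y\big),\label{eq:n1}\\
\|A_a(\sigma,t)\|^2&\ll(1+|t|)^DX\Lambda(X)\big(\sigma^{-1}+\log\log X\big)\qquad(0<\sigma\le\tfrac14).\label{eq:n2}
\end{align}
\end{para}

\begin{para}
Let $s=\frac12+it$. We have $A_a(0,t)=\frac1{2\pi i}\int_{(2)}\wt{V_0}(z)M^zL(s+z)\,dz$. Move the line to $\Re z=-2$ and apply \eqref{eq:FE}. This gives
\[
L(s)=A_a(0,t)+\omega_a(s)\sum_m\frac{\ov{\lambda(m)\psi(m)\chi_a(m)}}{|m|^{1-s}}\,V^*\Big(\frac{|m|M}{|a|^2}\Big),
\]
where
\[
V^*(x)=-\frac1{2\pi i}\int_{(-2)}\wt{V_0}(z)\frac{\gamma_{\psi\chi_a}(s+z)}{\gamma_{\psi\chi_a}(s)}x^z\,dz
=1-\frac1{2\pi i}\int_{(1/4)}\wt{V_0}(z)\frac{\gamma_{\psi\chi_a}(s+z)}{\gamma_{\psi\chi_a}(s)}x^z\,dz .
\]
Write the sum over $m$ as $\ov{A_a(0,t)}+\mathcal R_a$, and split $\mathcal R_a$ into dyadic pieces of length $N$. Use the second expression for $V^*$ when $N\le XY$, and the first otherwise.

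After splitting off the cube-full part of $m$, Theorem~\ref{thm:key} shows that a piece formed with a test function of frequency $t$ has squared norm $\ll(1+|t|)^DX\Lambda(X)$, whatever its length. The term $1-V_0(|m|/M)$ produces $O(\log Y)$ such pieces. The two integrals produce pieces with weights $(N/XY)^{1/4}$ and $(N/XY)^{-2}$. Hence
\[
\|\mathcal R_a\|^2\ll(1+|t|)^DX\Lambda(X)(\log Y)^2 .
\]
We now square $L(s)=A_a+\omega_a\ov{A_a}+\omega_a\mathcal R_a$, use \eqref{eq:n1} and Cauchy--Schwarz, and sum over the classes. The result is
\begin{multline}\label{eq:split}
\cM_\pi(X,t)=\mathfrak c_\pi(t)X(\log X)^\nu+2\Re\sum_a\mu^2(a)W\Big(\frac{|a|}X\Big)\frac{A_a(0,t)^2}{\omega_a(\frac12+it)}\\
+O\big((1+|t|)^DX(\log X)^{\nu-1/2}\log Y\big).
\end{multline}
\end{para}

\subsection{Proof of Theorems~\ref{thmA} and~\ref{thmC}, and of the upper bound in Theorem~\ref{thmB}}
By \eqref{eq:n1}, the middle term in \eqref{eq:split} at $t=0$ is at most $(\mathfrak c_\pi(0)+o(1))X(\log X)^\nu$. This proves the upper bounds at the central point.

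Now put $t=Tu$ in \eqref{eq:split} and integrate against $\phi(u)$. The function $A_a(0,t)^2/\omega_a(\frac12+it)$ is holomorphic in $t$ for $\Im t<\frac12$. Move the line of integration to $\Im u=\frac14$, and put $\sigma=T/4$. For real $t$,
\[
\bigg|\frac{A_a(0,t+i\sigma)^2}{\omega_a(\frac12-\sigma+it)}\bigg|\ll(1+|t|)^DX^{-2\sigma}|A_a(0,t+i\sigma)|^2=(1+|t|)^D|A_a(\sigma,t)|^2 .
\]
By \eqref{eq:n2}, the middle term therefore contributes $O\big(X\Lambda(X)(T^{-1}+\log\log X)\big)$. Since $\log Y=(\log\log X)^3$, the asymptotic formulas follow. \qed

\subsection{Proof of the lower bound in Theorem~\ref{thmB}}
We follow the method of Rudnick and Soundararajan \cite{RS}, and return to the characters $\chi_\ai$ of the introduction. The twisted second moment of \cite[\S\S10.4--10.5]{DIPP}, with twist $mn^{r-1}$, gives the following. There are $c_0,\delta_0>0$, and a positive multiplicative function $h$ with $h(p)=1+O(|p|^{-1/2})$, such that for coprime square-free $m,n$,
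\begin{multline*}
\sum_\ai\mu^2(\ai)\big|L^S(\tfrac12,\chi_\ai)\big|^2\chi_\ai(m)\ov{\chi_\ai(n)}\,W\Big(\frac{|\ai|}X\Big)\\
=c_0X\frac{h(mn)}{|mn|^{1/2}}\big(\log X+O(\log2|mn|)\big)+O\big(X^{1-\delta_0}|mn|\big).
\end{multline*}
Let $\delta>0$ be small, and put
\[
P_\ai=\sum_{|m|,|n|\le X^\delta}\frac{\mu^2(mn)}{|mn|^{1/2}}\chi_\ai(m)\ov{\chi_\ai(n)} .
\]
This is real, and the formula above gives
\[
\sum_\ai\mu^2(\ai)\big|L^S(\tfrac12,\chi_\ai)\big|^2P_\ai\,W\Big(\frac{|\ai|}X\Big)\gg X(\log X)^3 .
\]

Now expand $\sum_\ai P_\ai^2\,W(|\ai|/X)$ over all $\ai\in I(S)$. Since $r\ge3$, the quotient $mn'/(m'n)$ is an $r$-th power only when $(m,n)=(m',n')$. These terms contribute $O(X(\log X)^2)$. On each class, the other terms are smooth sums of nontrivial Hecke characters of modulus $X^{O(\delta)}$, and they contribute $O(X^{1/2+O(\delta)})$ in total. By Cauchy--Schwarz,
\[
\cM(X,0)\gg\frac{X^2(\log X)^6}{X(\log X)^2}=X(\log X)^4 .\qquad\qed
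\]

\end{document}
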